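\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\T{\mathcal{T}}
\def\W{\mathcal{W}}
\def\Hm{\mathcal{H}^1}
\def\e{\varepsilon}
\def\g{\gamma}
\def\G{\Gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title[Uniformization of planar sets of bounded turning]{Quasiconformal uniformization of planar sets of bounded turning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ahlfors and Rickman showed that planar curves of bounded turning can be straightened by quasiconformal maps of the plane. We prove the counterpart of their theorems for arbitrary closed sets: a closed planar set can be mapped onto a quasiconvex set by a quasiconformal map of the plane if and only if it is of bounded turning. Nothing is assumed about the topology of the set, its porosity, or the separation of its complementary components. The main tool is a simultaneous rectification theorem for families of quasiarcs, which may intersect each other arbitrarily. It implies that every family of disjoint uniform quasidisks is quasiconformally equivalent to a family of uniformly chord-arc domains. We also deduce that bounded John disks are exactly the quasiconformal images of bounded simply connected $BV$-extension domains.
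\end{abstract}

\maketitle

\section{Introduction}

Which planar sets become almost convex after a quasiconformal change of coordinates? The usual meaning of ``almost convex'' in geometric function theory is \emph{quasiconvex}: a set $X$ is $L$-quasiconvex if any two points $x,y\in X$ are joined by a curve in $X$ of length at most $L|x-y|$. Quasiconformal maps do not respect length, but they do respect relative diameter. Hence a quasiconformal image of a quasiconvex set is of \emph{bounded turning}: for some $C\geq1$, any two of its points $x,y$ lie in a subcontinuum of diameter at most $C|x-y|$. A set of bounded turning need not contain a single nonconstant rectifiable curve.

For curves, bounded turning is the only obstruction. Ahlfors \cite{Ahl63} proved this for Jordan curves and Rickman proved it for arcs. Throughout the paper, a quasiconformal map is an orientation preserving quasiconformal homeomorphism of $\C$, and a \emph{$K$-quasiarc} is the image of $[0,1]$ under a $K$-quasiconformal map.

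\begin{thm}[{\cite[Theorem 1]{Ric66}}]\label{thm:Rickman}
Every planar arc of $C$-bounded turning is a $K_0$-quasiarc, where $K_0$ depends only on $C$.
\end{thm}

(For the dependence of constants, see also \cite[Theorem 4.9]{TV80} and \cite[Theorem 6.2]{IV26}.) Beyond curves, positive results have required additional structure. Bonk \cite{Bon11} mapped carpets onto round carpets, which are quasiconvex, assuming that the peripheral circles are uniform quasicircles and are uniformly relatively separated. Ntalampekos \cite{Nta25} characterized the sets that are quasiconformally equivalent to the complement of a union of disjoint round disks; see \cite{Nta26} for a survey. Bonk and Meyer \cite{BM20} showed that doubling trees of bounded turning are quasisymmetric to geodesic trees, but their targets are abstract metric spaces. Recently, Ioannidis and Vellis \cite{IV26} obtained quasiconformal maps of the plane for trees of bounded turning whose branch points are uniformly separated. Their paper begins by raising the general problem, which we formulate as follows.

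\begin{quest}\label{quest}
Which closed sets $X\subset\C$ can be mapped onto a quasiconvex set by a quasiconformal map?
\end{quest}

Our main result is a complete answer.

\begin{thm}\label{thm:main}
A closed set $X\subset\C$ can be mapped onto a quasiconvex set by a quasiconformal map if and only if $X$ is of bounded turning.
\end{thm}

The dilatation of the map and the quasiconvexity constant depend only on the bounded turning constant. Moreover, finitely many sets can be treated by a single map, whose dilatation does not depend on their number; see Theorem \ref{thm:quant}.

Theorem \ref{thm:main} applies equally to trees, gaskets, carpets of positive area, and sets with interior. In particular, it removes the branch separation hypothesis from the quasiconvexity assertion of \cite[Theorem 1.5(2)]{IV26}. That theorem has two further conclusions, on Hausdorff dimension and on line segments through points other than leaves, which we do not address.

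The difficulty in Question \ref{quest} is that $X$ may have to be straightened at every location and at every scale. Each straightening costs a definite amount of dilatation, and the regions where this cost is paid are nested to infinite depth. In a tree one can pay the cost in the complement. In a general set there may be no room for that, and no family of model sets is available.

\subsection{Simultaneous rectification of quasiarcs}
We deduce Theorem \ref{thm:main} from a version of Theorem \ref{thm:Rickman} for infinitely many arcs. An arc is \emph{$L$-chord-arc} if it is $L$-quasiconvex, and the same term is used for Jordan curves. Consider the following conditions on a family $\A$ of nondegenerate arcs.
\begin{enumerate}
\item[(M)] \emph{Bounded multiplicity.} Each disk of radius $r$ meets at most $N$ arcs of $\A$ that have diameter at least $r$.
\item[(P)] \emph{Carleson packing.} For each disk $B$ of radius $r$,
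\[ \sum_{\g\in\A,\ \g\subset B}(\diam\g)^2\leq \Lambda r^2. \]
\end{enumerate}

\begin{thm}\label{thm:rect}
Let $K>K_0\geq1$, and let $\A$ be a family of $K_0$-quasiarcs that satisfies \textup{(M)} and \textup{(P)}. There exists a $K$-quasiconformal map $f$ such that $f(\g)$ is $L$-chord-arc for every $\g\in\A$. The constant $L$ depends only on $K_0,K,N,\Lambda$.
\end{thm}

The arcs may cross or overlap in any way, so the theorem applies to every finite family. Condition (P) cannot be omitted; see Remark \ref{rem:packing}. The essential point for us is that $K$ does not depend on $N$ or $\Lambda$.

\begin{cor}\label{cor:disks}
Let $(D_i)$ be pairwise disjoint images of the unit disk under $K_0$-quasiconformal maps. There exists a $K$-quasiconformal map $f$ such that every curve $f(\partial D_i)$ is $L$-chord-arc, with $K$ and $L$ depending only on $K_0$.
\end{cor}

Unlike in \cite{Bon11,Nta25}, there is no hypothesis on the relative position of the domains. Round images cannot be expected here, since two of the domains may share a boundary arc.

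\subsection{John disks and polynomial dynamics}
A bounded domain $D$ is a \emph{John domain} if there are $z_0\in D$ and $c>0$ such that each $z\in D$ is joined to $z_0$ by a curve along which the distance to $\partial D$ is at least $c$ times the length traveled from $z$. It is a \emph{$BV$-extension domain} if functions of bounded variation in $D$ extend to the plane with controlled norm. Theorem \ref{thm:main} shows that the first class is the quasiconformal saturation of the second.

\begin{cor}\label{cor:John}
A bounded simply connected domain $D\subset\C$ is a John domain if and only if $f(D)$ is a $BV$-extension domain for some quasiconformal map $f$.
\end{cor}

One motivation in \cite{IV26} is to reduce the study of Julia sets of uniformly quasiregular maps to sets with short curves. Recall that a polynomial is \emph{semihyperbolic} if it has no parabolic cycle and no recurrent critical point in its Julia set.

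\begin{cor}\label{cor:Julia}
A polynomial of degree at least two with connected Julia set is semihyperbolic if and only if it is quasiconformally conjugate to a uniformly quasiregular map whose filled Julia set is quasiconvex.
\end{cor}

\subsection{Overview of the paper}
Section \ref{sec:prelim} collects notation and standard facts.

In Section \ref{sec:surgery} we rectify families of relatively separated quasiarcs. To prevent dilatation from accumulating, at each stage we discard the Beltrami coefficient on the whole region where work remains to be done, and write a new one there. By (P), this region has small density, so the map changes little. We then restore the old map on the finished arcs by smoothing at the Whitney scale. The smoothing follows the idea of Tukia and V\"ais\"al\"a \cite{TV84} of gluing maps that are locally close to similarities. In Section \ref{sec:rect} we remove the separation hypothesis and prove Theorem \ref{thm:rect}.

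In Section \ref{sec:network} we construct a family of quasiarcs in a set $X$ of bounded turning, whose rectification forces $X$ to become quasiconvex. The arcs come from a theorem of Tukia \cite{Tuk96}. They are placed only near points that see holes of $X$ at many scales, and this gives (P). Elsewhere it suffices to follow line segments and make detours around holes, a device familiar from the work of Hakobyan and Herron \cite{HH08}. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and of the corollaries.

\section{Preliminaries}\label{sec:prelim}

Open and closed disks are denoted by $B(z,r)$ and $\overline B(z,r)$, the length of a curve by $\ell(\cdot)$, the length of an interval by $|\cdot|$, and Hausdorff $1$-measure by $\Hm$. The subarc of an arc $\g$ between $x$ and $y$ is $\g[x,y]$. The symbols $\lesssim$ and $\simeq$ hide constants that depend only on the parameters of the statement being proved. For a bounded open set $U$ we write
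\[ \rho_U(z)=\dist(z,\C\setminus U). \]
This is a $1$-Lipschitz function on $\C$. The distance to the empty set is infinite.

\subsection{Bounded turning sets and curves}
We use the following theorem of Tukia.

\begin{lem}[{\cite{Tuk96}; see also \cite{Mac08}}]\label{lem:Tukia}
Any two distinct points of a closed set $X\subset\C$ of $C$-bounded turning are the endpoints of an arc in $X$ of $C_1$-bounded turning, where $C_1\geq1$ depends only on $C$.
\end{lem}

Let $X$ be of $C$-bounded turning, let $x,y\in X$, $r=|x-y|>0$, and $\kappa>0$. Then there is a chain
\begin{equation}\label{eq:chain}
x=x_0,x_1,\dots,x_J=y \quad\text{in } X\cap\overline B(x,Cr),\qquad 0<|x_i-x_{i+1}|\leq\kappa r,
\end{equation}
with $J$ bounded in terms of $C$ and $\kappa$. Indeed, such chains exist by connectedness. In one with the fewest points, nonconsecutive points are more than $\kappa r$ apart.

We will also modify curves in the following standard way. Suppose that countably many nonoverlapping subcurves of a rectifiable curve $\beta$ are replaced by curves $\beta_j$ with the same endpoints, and that $\sum\ell(\beta_j)<\infty$. The result is again a curve, because $\diam\beta_j\to0$, and its length is at most $\ell(\beta)+\sum\ell(\beta_j)$.

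\subsection{Maps}
We write $\mu_f$ and $K_f$ for the Beltrami coefficient and the pointwise dilatation of $f$. A map is an \emph{$L$-quasisimilarity} on a set if a positive multiple of it is $L$-bi-Lipschitz there. Besides the measurable Riemann mapping theorem and the Koebe distortion theorem, we need four facts. The first three can be found in \cite{AIM09}.

\smallskip
(Q1) There is a homeomorphism $\eta=\eta_K$ of $[0,\infty)$, with $\eta(t)\geq t$, such that every $K$-quasiconformal map $f$ and its inverse are $\eta$-quasisymmetric:
\[ |f(x)-f(u)|\leq\eta\left(\frac{|x-u|}{|x-v|}\right)|f(x)-f(v)| \qquad (v\neq x). \]
In particular, bounded turning is preserved quantitatively. Also, if $r=|x-y|>0$ and $u\in\overline B(x,br)$, then for every $v$
\begin{equation}\label{eq:small}
|f(u)-f(v)|\leq(1+\eta(b))\,\eta\left(\frac{2|u-v|}{r}\right)|f(x)-f(y)|.
\end{equation}
To see this, compare $v$ with a point of $\{x,y\}$ at distance at least $r/2$ from $u$.

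(Q2) If $f$ is $K$-quasiconformal, $B$ is a disk, and $E\subset B$ is measurable, then
\[ \area f(B)\simeq(\diam f(B))^2,\qquad \frac{\area f(E)}{\area f(B)}\lesssim\left(\frac{\area E}{\area B}\right)^{1/K}. \]

(Q3) The $K$-quasiconformal maps that fix $0$ and $1$ form a compact family under locally uniform convergence. If the Beltrami coefficients of a sequence in this family tend to $0$ in measure on bounded sets, then the sequence converges to the identity.

(Q4) Let $G$ be a quasiconformal map and let $W$ be a bounded open set. A homeomorphism of $\C$ that is quasiconformal in $W$ and equals $G$ outside $W$ is quasiconformal. Its derivative equals that of $G$ almost everywhere outside $W$. See \cite[Theorem 1]{Ric69} or \cite[Lemma 2]{DH85}.

\smallskip
By (Q1), to show that a quasiarc is chord-arc it is enough to show that $\ell(\alpha)\lesssim\diam\alpha$ for all its subarcs $\alpha$. By (Q3) and the lower semicontinuity of length, it is enough to prove Theorem \ref{thm:rect}, and Proposition \ref{prop:separated} below, for finite families. Here we use that (P) forces the family to be countable.

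\section{Surgery on sets of small density}\label{sec:surgery}

A family of arcs is \emph{$s$-separated} if $\dist(\g,\g')\geq s\min\{\diam\g,\diam\g'\}$ for any two distinct members. This section is devoted to the following special case of Theorem \ref{thm:rect}.

\begin{prop}\label{prop:separated}
Let $K>K_0\geq1$ and $s\in(0,1]$. Let $\A$ be an $s$-separated family of $K_0$-quasiarcs that satisfies \textup{(P)}. There exists a $K$-quasiconformal map that sends every arc of $\A$ onto an $L$-chord-arc, where $L$ depends only on $K_0,K,s,\Lambda$.
\end{prop}

\subsection{Changing a Beltrami coefficient}
The next lemma lets us change the Beltrami coefficient of a map on a set of small density in $U$, up to a mild error, without changing the map outside $U$.

\begin{lem}\label{lem:surgery}
Given $K\geq1$ and $\lambda>1$, there exist $\e,a>0$ with the following property. Let $U$ be a bounded open set and let $f,g$ be $K$-quasiconformal maps. Suppose that $\mu_f=\mu_g$ almost everywhere outside a measurable set $V$, and that
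\begin{equation}\label{eq:sparse}
\area\bigl(V\cap B(z,\rho_U(z)/2)\bigr)\leq\e\rho_U(z)^2\qquad\text{for all } z\in U.
\end{equation}
Then there exists a quasiconformal map $h$ such that
\begin{enumerate}[(i)]
\item $h=f$ outside $U$, and $K_h=K_f$ almost everywhere outside $U$;
\item $K_h\leq\lambda K_g$ almost everywhere in $U$;
\item for each $z\in U$, the map $h\circ g^{-1}$ is a $2$-quasisimilarity on $g(B(z,a\rho_U(z)))$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $G=f\circ g^{-1}$, $W=g(U)$, and $\delta=\rho_W$. The map $G$ is $K^2$-quasiconformal and $\mu_G=0$ almost everywhere outside $g(V)$. By (Q1), there is $c=c(K)\in(0,1)$ such that, for $z\in U$ and $w=g(z)$,
\[ B(w,c\delta(w))\subset g\bigl(B(z,\rho_U(z)/2)\bigr)\subset B(w,\delta(w)/c). \]
Hence (Q2) gives
\begin{equation}\label{eq:sparse2}
\area\bigl(g(V)\cap B(w,c\delta(w))\bigr)\lesssim\e^{1/K}\delta(w)^2.
\end{equation}

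Let $\kappa\in(0,1/10)$ be a small constant, to be chosen in terms of $\lambda$. By (Q3), there is $q\in(0,1/4)$ with the following property. If a $K^2$-quasiconformal map fixes $0$ and $1$, and its Beltrami coefficient vanishes in $B(0,1/q)$ outside a set of area at most $q$, then the map is within $\kappa$ of the identity on $B(0,4)$.

Let $t$ be a small multiple of the regularized distance function of $W$ \cite[Chapter VI, Theorem 2]{Ste70}. Thus $t$ is smooth in $W$, $t\simeq\delta$, $t\leq cq\delta$, and $|\nabla t|\leq1/2$. If $\e$ is small enough, then by \eqref{eq:sparse2} the property above applies to
\[ \zeta\mapsto\frac{G(w+t(w)\zeta)-G(w)}{G(w+t(w))-G(w)} \]
for every $w\in W$. So there is a complex affine map $S_w$ with $S_w(w)=G(w)$ and
\begin{equation}\label{eq:affine}
|G-S_w|\leq\kappa r(w)\quad\text{on } B(w,4t(w)),\qquad\text{where } r(w)=|S_w'|\,t(w).
\end{equation}

Fix a smooth, radial, nonnegative function $\chi$ that is supported in the unit disk and has integral $1$. Define $\Phi=G$ outside $W$, and
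\[ \Phi(v)=t(v)^{-2}\int_\C G(\xi)\,\chi\left(\frac{\xi-v}{t(v)}\right)d\!\area(\xi)\qquad\text{for } v\in W. \]
Then $\Phi$ is continuous on $\C$ and smooth in $W$. This averaging reproduces affine maps. If $v\in B(w,t(w))$, then $t(w)/2\leq t(v)\leq 3t(w)/2$. So the kernel is supported in $B(w,4t(w))$, and its gradient in $v$ is at most an absolute multiple of $t(w)^{-3}$. Applying the averaging to $G-S_w$, we obtain
\begin{equation}\label{eq:C1}
|\Phi-S_w|\leq\kappa r(w),\qquad \|D\Phi-DS_w\|\leq c_\chi\kappa|S_w'|\qquad\text{on } B(w,t(w)),
\end{equation}
with an absolute constant $c_\chi$. We choose $\kappa$ so small that \eqref{eq:C1} makes $\Phi$ a $\lambda$-quasiconformal $2$-quasisimilarity on each disk $B(w,t(w))$.

We check that $\Phi$ is injective. By \eqref{eq:affine},
\[ B(G(w),r(w)/2)\subset G\bigl(B(w,t(w))\bigr)\subset G(W). \]
Since $|\Phi(w)-G(w)|\leq\kappa r(w)$, it follows that $\Phi(W)\subset G(W)$. This set is disjoint from $\Phi(\C\setminus W)$. Next, suppose that $\Phi(v)=\Phi(w)$, where $v,w\in W$ and $r(v)\leq r(w)$. Then $|G(v)-G(w)|\leq2\kappa r(w)<r(w)/2$. Hence $v\in B(w,t(w))$, and so $v=w$.

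Being continuous, injective and proper, $\Phi$ is a homeomorphism of $\C$. By (Q4) it is quasiconformal, and $h=\Phi\circ g$ satisfies (i) and (ii). For (iii), note that $g(B(z,a\rho_U(z)))\subset \overline B(w,\eta_K(a)\delta(w))$, where $w=g(z)$. This disk lies in $B(w,t(w))$ if $a$ is small.
\end{proof}

\subsection{Separated families}

\begin{proof}[Proof of Proposition \ref{prop:separated}]
We may assume that $\A$ is finite. For $\g\in\A$, let $d_\g=\diam\g$, let $\psi_\g$ be a $K_0$-quasiconformal map with $\psi_\g([0,1])=\g$, and let
\[ N_\g(\sigma)=\{z:\dist(z,\g)<\sigma d_\g\}. \]
By (Q1) and (Q2), $\area N_\g(\sigma)\leq\omega(\sigma)d_\g^2$, where $\omega$ depends only on $K_0$ and $\omega(\sigma)\to0$ as $\sigma\to0$. Set $\lambda=(K/K_0)^{1/2}$, and let $\e,a$ be given by Lemma \ref{lem:surgery}. Fix $\sigma\in(0,s/4]$ with $100\Lambda\omega(\sigma)\leq\e s^2$.

We construct families $\A_n\subset\A$, bounded open sets $U_n$, and $K$-quasiconformal maps $f_n$ with the following properties.
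\begin{enumerate}[(a)]
\item If $\g\in\A_n$, then $\dist(\g,\C\setminus U_n)\geq sd_\g/2$.
\item $K_{f_n}\leq\lambda K_0$ almost everywhere in $U_n$.
\item If $\g\in\A\setminus\A_n$, then $\g\cap U_n=\emptyset$ and $f_n(\g)$ is $L$-chord-arc.
\end{enumerate}
We begin with $\A_0=\A$, a large disk $U_0$, and the identity map $f_0$. Suppose that stage $n$ is complete and $\A_n\neq\emptyset$. Define
\[ V=\bigcup_{\g\in\A_n}N_\g(\sigma)\subset U_n,\qquad \T=\{\g\in\A_n:\dist(\g,\C\setminus V)\leq3d_\g\}. \]
A boundary point of $V$ lies in the closure of some $N_\g(\sigma)$, so $\T\neq\emptyset$. Set
\[ \A_{n+1}=\A_n\setminus\T,\qquad U_{n+1}=V\setminus\bigcup_{\g\in\T}\g. \]

\emph{Step 1: $V$ has small density.} Let $z\in U_n$ and $\rho=\rho_{U_n}(z)$. If $\g\in\A_n$ and $N_\g(\sigma)$ meets $B(z,\rho/2)$, then (a) gives $(s/2-\sigma)d_\g\leq3\rho/2$. Hence $d_\g\leq6\rho/s$ and $\g\subset B(z,10\rho/s)$. By (P),
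\[ \area\bigl(V\cap B(z,\rho/2)\bigr)\leq\omega(\sigma)\Lambda(10\rho/s)^2\leq\e\rho^2. \]

\emph{Step 2: the arcs of $\T$ have disjoint neighborhoods.} Let $\g,\g'\in\T$ be distinct, with $d_\g\geq d_{\g'}$. If $\dist(\g,\g')<\sigma d_\g/2$, then $\rho_V>\sigma d_\g/2$ at some point of $\g'$. Since $\rho_V\leq4d_{\g'}$ on $\g'$, this gives $d_{\g'}>\sigma d_\g/8$. So in all cases $\dist(\g,\g')\geq s\sigma d_\g/8$. With $\sigma'=s\sigma/16$, the sets $N_\g(\sigma')$, $\g\in\T$, are therefore pairwise disjoint.

\emph{Step 3: the new map.} Let $g$ be a quasiconformal map with
\[ \mu_g=\begin{cases}\mu_{\psi_\g^{-1}}&\text{on } N_\g(\sigma'),\ \g\in\T,\\ 0&\text{on the rest of } V,\\ \mu_{f_n}&\text{outside } V.\end{cases} \]
It is $K$-quasiconformal. By Step 1, Lemma \ref{lem:surgery} applies to $U_n,V,f_n,g$. Let $f_{n+1}$ be the resulting map. Almost everywhere, its dilatation is at most $\lambda K_0$ in $V$, at most $\lambda^2K_0=K$ in $U_n\setminus V$, and equal to that of $f_n$ outside $U_n$. Thus $f_{n+1}$ is $K$-quasiconformal and satisfies (b).

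\emph{Step 4: properties \textup{(a)} and \textup{(c)}.} Let $\g\in\A_{n+1}$, so that $\dist(\g,\C\setminus V)>3d_\g$. If $\g'\in\T$ and $\dist(\g,\g')<d_\g$, then $3d_\g<d_\g+4d_{\g'}$. Hence $d_{\g'}>d_\g/2$, and separation gives $\dist(\g,\g')\geq sd_\g/2$. This proves (a).

The arcs of $\A\setminus\A_n$ lie outside $U_n$, where $f_{n+1}=f_n$. So we need to check (c) only for $\g\in\T$. The map $g\circ\psi_\g$ is conformal in $\psi_\g^{-1}(N_\g(\sigma'))$. By (Q1), this set contains a neighborhood of $[0,1]$ of definite width. By the Koebe distortion theorem, there is $c>0$, depending only on $K_0,K,s,\Lambda$, such that $g\circ\psi_\g$ is a $2$-quasisimilarity on each interval $I\subset[0,1]$ with $|I|\leq c$. By (a) at stage $n$, after decreasing $c$, each such $\psi_\g(I)$ lies in a disk $B(z,a\rho_{U_n}(z))$. Lemma \ref{lem:surgery}(iii) now shows that $f_{n+1}\circ\psi_\g$ is a $4$-quasisimilarity on $I$. Every subinterval of $[0,1]$ is a union of at most $1+1/c$ such intervals. Hence
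\[ \ell(\alpha)\leq16(1+1/c)\diam\alpha \]
for every subarc $\alpha$ of $f_{n+1}(\g)$. This gives (c), with $L$ independent of $n$.

After finitely many stages $\A_n=\emptyset$, and $f_n$ is the required map.
\end{proof}

\section{Simultaneous rectification of quasiarcs}\label{sec:rect}

To prove Theorem \ref{thm:rect}, we apply Proposition \ref{prop:separated} to pieces of each arc that stay away from the larger arcs. The next lemma is used to add up the lengths of these pieces.

\begin{lem}\label{lem:free}
Let $\beta,\beta'$ be arcs of $C$-bounded turning, let $z\in\beta$, and let $t=\dist(z,\beta')>0$. If no endpoint of $\beta'$ lies in $\overline B(z,10Ct)$, then there exists $v\in\beta'\cap\overline B(z,5Ct)$ with $\dist(v,\beta)\geq t/(10C)$.
\end{lem}

\begin{proof}
Put $c=1/(10C)$, and let $w\in\beta'$ satisfy $|w-z|=t$. There is a subarc $\alpha\subset\beta'\cap\overline B(z,5Ct)$ that contains $w$ and has its endpoints $u_0,u_1$ on $\partial B(z,5Ct)$. Suppose that every point of $\alpha$ is at distance less than $ct$ from $\beta$.

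Choose finitely many points in order along $\alpha$, including $u_0,w,u_1$, with consecutive points less than $ct$ apart. Assign to each a point of $\beta$ at distance less than $ct$. Let $b_0,b,b_1$ be the points assigned to $u_0,w,u_1$. The subarcs of $\beta$ between consecutive assigned points have diameter at most $3t/10$. Therefore, for $j=0,1$, every point of $\beta[b_j,b]$ is within $2t/5$ of $\alpha[u_j,w]$. In particular,
\[ z\notin\beta[b_0,b]\cup\beta[b,b_1]. \]

If $b_0\in\beta[b,b_1]$, then $u_0$ is within $t/2$ of a point of $\alpha[w,u_1]$. The subarc of $\beta'$ from $u_0$ to that point contains $w$, so its diameter is at least $(5C-1)t>Ct/2$. This is impossible. Likewise $b_1\notin\beta[b,b_0]$. So $b$ lies between $b_0$ and $b_1$, and $\beta[z,b]$ contains $b_0$ or $b_1$. But then
\[ \diam\beta[z,b]\geq(5C-c)t>C(1+c)t\geq C|z-b|, \]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
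We may assume that $\A=\{\g_1,\g_2,\dots\}$ is finite, and that $\diam\g_i$ is nonincreasing. Write $\g_i=\psi_i([0,1])$, where $\psi_i$ is $K_0$-quasiconformal, and set
\[ F_i=\psi_i^{-1}(\g_1\cup\dots\cup\g_{i-1}). \]
Let $\mathcal I_i$ be the collection of maximal closed dyadic intervals $I\subset[0,1]$ with $|I|\leq\dist(I,F_i)$. These intervals cover $[0,1]\setminus F_i$.

\emph{Step 1: a separated family.} Choose $\sigma\in(0,1/4]$ with $\eta_{KK_0}(\sigma)\leq1/8$. In each $I\in\mathcal I_i$ we carry out the Cantor construction with ratio $\sigma$. That is, $I$ is the interval of level $0$, and an interval $J$ of level $k$ is divided into two end intervals of length $\sigma|J|$, which have level $k+1$, and a closed \emph{middle piece}. Let $\A'$ consist of the arcs $\psi_i(P)$, where $P$ is a middle piece arising from $\mathcal I_i$ and $i$ is arbitrary. These are $K_0$-quasiarcs.

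Let $P$ be the middle piece of $J$. Any other middle piece $P'$ with the same index $i$ and with $|P'|\geq|P|$ misses the interior of $J$. Hence $\dist(P,P')\geq\sigma|P|$. Also $\dist(P,F_i)\geq|P|$. By (Q1), the family $\A'$ is $s$-separated, with $s$ depending only on $K_0$ and $K$.

For a fixed $i$, the disks that have the middle pieces as diameters are disjoint. By (Q1) and (Q2), the image under $\psi_i$ of the disk with diameter $P$ has diameter $\simeq\diam\psi_i(P)$ and area $\simeq(\diam\psi_i(P))^2$. So for any disk $B(z,r)$,
\[ \sum_{P:\ \psi_i(P)\subset B(z,r)}(\diam\psi_i(P))^2\lesssim\min\{r,\diam\g_i\}^2. \]
Among the arcs $\g_i$ that meet $B(z,r)$, at most $N$ have diameter at least $r$, and the others lie in $B(z,2r)$. Summing over $i$, we see that $\A'$ satisfies (P) with a controlled constant.

By Proposition \ref{prop:separated}, there is a $K$-quasiconformal map $f$ that makes the arcs of $\A'$ uniformly chord-arc. Set $\beta_i=f(\g_i)$ and $E_i=\beta_1\cup\dots\cup\beta_i$. The arcs $\beta_i$ are of $C$-bounded turning for some $C=C(K_0,K)$.

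\emph{Step 2: a local estimate.} We claim that there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq:local}
\Hm(\beta_i\cap B(z,t))\lesssim t\qquad\text{if } z\in\beta_i\text{ and } 0<t\leq c_0\dist(z,E_{i-1}).
\end{equation}
Put $g=f\circ\psi_i$ and fix $I\in\mathcal I_i$. By the choice of $\sigma$, the two end intervals $J'$ of a construction interval $J\subset I$ satisfy $\diam g(J')\leq\frac14\diam g(J)$. So the images of the descendants of $J$ that are $k$ levels below it have total diameter at most $2^{-k}\diam g(J)$. It follows that the image of the Cantor set has zero $\Hm$-measure. Summing over the middle pieces gives $\ell(g(J))\lesssim\diam g(J)$.

Now let $I'\subsetneq I$ be a nondegenerate closed interval, and choose $k\geq1$ with $\sigma^k|I|\leq|I'|<\sigma^{k-1}|I|$. Then $I'$ meets at most one interval of level $k-1$, and hence at most two intervals $J$ of level $k$. For these, $\diam g(J)\lesssim\diam g(I')$ by (Q1). The rest of $I'$ consists of at most three subintervals of middle pieces. Therefore
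\begin{equation}\label{eq:Cantor}
\ell(g(I'))\lesssim\diam g(I')\qquad\text{for every interval } I'\subset I.
\end{equation}

For $i=1$ we have $\mathcal I_1=\{[0,1]\}$, and \eqref{eq:local} follows from \eqref{eq:Cantor} and bounded turning. For $i>1$, let $I'$ be the smallest interval containing $[0,1]\cap g^{-1}(\overline B(z,t))$, and let $D=\dist(g^{-1}(z),F_i)$. Bounded turning gives $\diam g(I')\lesssim t$. If $c_0$ is small, then $|I'|\leq D/10$ by (Q1). If $I\in\mathcal I_i$ meets $I'$ and $I\neq[0,1]$, then the maximality of $I$ gives $D\leq|I'|+4|I|$, so $|I|>|I'|$. Thus $I'$ is covered by at most two intervals of $\mathcal I_i$, and \eqref{eq:local} again follows from \eqref{eq:Cantor}.

\emph{Step 3: induction on the multiplicity.} We show that for each $k\geq0$ there is a constant $L_k$ such that, for all $i,w,r$,
\begin{equation}\label{eq:induction}
\Hm(E_i\cap B(w,r))\leq L_kr\quad\text{if at most $k$ of } \beta_1,\dots,\beta_i\text{ meet } B(w,2r).
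\end{equation}
For $k=0$ this is trivial. Let $k\geq1$, and allow implicit constants to depend on $k$. After decreasing $i$, we may assume that $\beta_i$ meets $B(w,2r)$. Cover $B(w,3r/2)$ by a bounded number of disks of radius $r/4$ centered in it. The induction hypothesis gives
\begin{equation}\label{eq:earlier}
\Hm(E_{i-1}\cap B(w,3r/2))\lesssim r.
\end{equation}

It remains to estimate $Z=(\beta_i\cap B(w,r))\setminus E_{i-1}$. For $z\in Z$, let
\[ t(z)=\min\{\dist(z,E_{i-1}),\,r/(20C)\}. \]
By the Vitali covering lemma, there are points $z_\nu\in Z$ such that, with $t_\nu=t(z_\nu)$, the disks $B(z_\nu,c_0t_\nu/5)$ are disjoint and the disks $B(z_\nu,c_0t_\nu)$ cover $Z$. By \eqref{eq:local}, $\Hm(Z)\lesssim\sum t_\nu$.

By disjointness, only boundedly many indices have $t_\nu=r/(20C)$. For each other index, choose $j(\nu)<i$ with $\dist(z_\nu,\beta_{j(\nu)})=t_\nu$. The arc $\beta_{j(\nu)}$ meets $B(w,2r)$, so there are at most $k-1$ possibilities for it.

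Consider first the indices for which an endpoint $e$ of $\beta_{j(\nu)}$ satisfies $|z_\nu-e|\leq10Ct_\nu$. For a fixed $e$, disjointness allows only boundedly many $t_\nu$ in each dyadic range. So these indices contribute $\lesssim r$ to the sum.

For each remaining index, Lemma \ref{lem:free} provides a point $v_\nu\in\beta_{j(\nu)}$. The disk $B_\nu=B(v_\nu,t_\nu/(20C))$ lies in $B(w,3r/2)$. The arc $\beta_{j(\nu)}$ passes through its center and leaves it, so $\Hm(E_{i-1}\cap B_\nu)\gtrsim t_\nu$. Every $\zeta\in B_\nu$ satisfies $\dist(\zeta,\beta_i)\simeq t_\nu$ and $|\zeta-z_\nu|\lesssim t_\nu$. By disjointness once more, the disks $B_\nu$ have bounded overlap. Hence \eqref{eq:earlier} shows that these indices also contribute $\lesssim r$. This proves \eqref{eq:induction}.

\emph{Step 4: conclusion.} Let $\alpha$ be a subarc of $\beta_i$, let $w\in\alpha$, and let $r=2\diam\alpha$. By (Q1), $f^{-1}(B(w,2r))$ is covered by a bounded number of disks of radius $\diam f^{-1}(\alpha)$. Each of $\g_1,\dots,\g_i$ has diameter at least this radius. By (M), the number of arcs $\beta_1,\dots,\beta_i$ that meet $B(w,2r)$ is bounded in terms of $K$ and $N$. Now \eqref{eq:induction} gives $\ell(\alpha)\lesssim\diam\alpha$.
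\end{proof}

\begin{rem}\label{rem:packing}
Condition (P) cannot be dropped, even for separated families. Fix a nonrectifiable quasiarc $\g$ of diameter $1$ through $0$. At stage $n$, divide $[0,1]^2$ into squares of side $r_n$. In each square that misses the arcs chosen earlier, place the translate of $(r_n/10)\g$ based at the center. Since quasiarcs have zero area, we can choose $r_n\to0$ so that the unused squares have total area at most $2^{-n}$. The resulting family is $1$-separated, so it satisfies (M). Almost every point of $[0,1]^2$ lies in a used square for all large $n$. A quasiconformal map has an invertible derivative at one of these points. If it made all the arcs uniformly chord-arc, then blowing up at that point would show that an invertible linear image of $\g$ is rectifiable.
\end{rem}

\section{Networks of quasiarcs in sets of bounded turning}\label{sec:network}

The following proposition reduces Theorem \ref{thm:main} to Theorem \ref{thm:rect}.

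\begin{prop}\label{prop:network}
Let $X\subset\C$ be a closed set of $C$-bounded turning, let $K\geq1$, and let $R>0$. There exists a family $\A$ of arcs in $X$ with the following properties.
\begin{enumerate}[(i)]
\item The members of $\A$ are $K_0$-quasiarcs, where $K_0$ depends only on $C$.
\item $\A$ satisfies \textup{(M)} and \textup{(P)}, with constants depending only on $C$ and $K$.
\item Suppose that $f$ is $K$-quasiconformal and that $f(\g)$ is $L$-chord-arc for every $\g\in\A$. Then, for all $x,y\in X\cap B(0,R)$, the points $f(x),f(y)$ are joined by a curve in $f(X)$ of length at most $L'|f(x)-f(y)|$. Here $L'$ depends only on $C,K,L$.
\end{enumerate}
\end{prop}

For the rest of the section, fix $X,C,K,R$, and assume that $X\neq\emptyset$. Let $\eta=\eta_K$ and let $C_1$ be as in Lemma \ref{lem:Tukia}. Set
\[ b=2C+4,\qquad\vartheta(t)=(1+\eta(b))\,\eta(2t). \]
Note that $\vartheta(t)\geq t$, and that $\vartheta$ is the function that appears in \eqref{eq:small}. Choose $\theta>0$ so that
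\begin{equation}\label{eq:theta}
\theta\leq\frac1{100C_1},\qquad\vartheta(2\theta(b+1))\leq\frac18,
\end{equation}
and then let
\begin{equation}\label{eq:HAM}
H=\max\{C+2,\,2\eta(1)/\theta\},\qquad A=20H\eta(2),\qquad M=\lceil16\pi A^2\rceil.
\end{equation}
All these constants depend only on $C$ and $K$.

\subsection{Construction of the network}
Write $d(z)=\dist(z,X)$. Let $\W$ be a Whitney decomposition of $\C\setminus X$ \cite[Chapter VI]{Ste70}. It consists of closed squares with disjoint interiors, and
\begin{equation}\label{eq:Whitney}
\diam Q\leq d(z)\leq5\diam Q\qquad\text{for } z\in Q\in\W.
\end{equation}
Let $c_Q$ be the center of $Q$, and put $B_Q=B(c_Q,A\diam Q)$.

We define open sets $U_0\supset V_0\supset U_1\supset V_1\supset\cdots$, starting with $U_0=B(0,5bR)$. Given $U_n$, let
\begin{align*}
\W_n&=\{Q\in\W:B(c_Q,3A\diam Q)\subset U_n\},\\
V_n&=\{z: z\in B_Q\text{ for at least $M$ squares } Q\in\W_n\}.
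\end{align*}
Put $\rho_n=\rho_{V_n}$ and
\[ V_n^*=\{z\in V_n:d(z)\leq\theta\rho_n(z)\}\supset X\cap V_n. \]

Choose a maximal set $P_n\subset X\cap V_n$ for which the disks $B(p,\theta\rho_n(p)/10)$, $p\in P_n$, are pairwise disjoint. By maximality, each $x\in X\cap V_n$ is within $\theta\rho_n(x)/4$ of $P_n$. We can therefore choose a map $\pi_n:V_n^*\to P_n$ with
\begin{equation}\label{eq:pi}
|\pi_n(z)-z|\leq2\theta\rho_n(z).
\end{equation}
For $z\in X\setminus V_n$ we set $\pi_n(z)=z$, so that \eqref{eq:pi} still holds.

For all $p,q\in P_n$ with $|p-q|\leq10\theta\rho_n(p)$, use Lemma \ref{lem:Tukia} to choose an arc $\g_{pq}\subset X$ of $C_1$-bounded turning from $p$ to $q$. If $p=q$, let $\g_{pp}=\{p\}$. We call all these sets the \emph{arcs of generation $n$}, and denote their union by $\G_n$. They satisfy
\begin{equation}\label{eq:diam}
\diam\g_{pq}\leq10C_1\theta\rho_n(p)\leq\rho_n(p)/10.
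\end{equation}
If $\g_{pq}$ meets $B(z,\rho_n(z)/2)$, then $p,q\in\overline B(z,2\rho_n(z)/3)$, where $\rho_n\geq\rho_n(z)/3$. Comparing areas, we find $N_0=N_0(\theta)$ such that
\begin{equation}\label{eq:N0}
\text{each disk } B(z,\rho_n(z)/2)\text{ meets at most $N_0$ arcs of generation $n$.}
\end{equation}
In particular, $\G_n$ is relatively closed in $V_n$. We complete the inductive step by setting
\[ U_{n+1}=V_n\setminus\G_n. \]
For $x\in X$, the point $\pi_n(x)$ lies outside $U_{n+1}$. So \eqref{eq:pi} gives $\rho_{n+1}(x)\leq2\theta\rho_n(x)$, and
\begin{equation}\label{eq:shrink}
\lim_{n\to\infty}\rho_n(x)=0\qquad\text{for all } x\in X.
\end{equation}

Let $\A$ be the family of nondegenerate arcs of all generations. Proposition \ref{prop:network}(i) follows from Theorem \ref{thm:Rickman}. The next lemma gives (ii).

\begin{lem}\label{lem:MP}
The family $\A$ satisfies \textup{(M)} and \textup{(P)}, with constants depending only on $C$ and $K$.
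\end{lem}

\begin{proof}
Suppose that $B(z,r)$ meets an arc $\g_{pq}$ of generation $n$ with diameter at least $r$. By \eqref{eq:diam}, $r\leq\rho_n(p)/10$ and $|z-p|\leq\rho_n(p)/5$. Hence $B(z,r)\subset B(z,\rho_n(z)/2)\subset V_n$. Arcs of earlier generations lie outside $V_n$, so they miss $B(z,r)$. Thus all arcs of diameter at least $r$ that meet $B(z,r)$ have the same generation, and (M) follows from \eqref{eq:N0}.

For (P), let $p\in P_n$ and $t_p=\theta\rho_n(p)/10$. Suppose that $Q\in\W_{n+1}$ and that $B_Q$ meets $B(p,t_p)$. Since $p\notin U_{n+1}$, the definition of $\W_{n+1}$ gives $\diam B_Q\leq t_p$, so $Q\subset B(p,2t_p)$. As $\area B_Q=2\pi A^2\area Q$, we obtain
\[ M\area\bigl(V_{n+1}\cap B(p,t_p)\bigr)\leq2\pi A^2\area B(p,2t_p). \]
By the choice of $M$, the set $Z_p=B(p,t_p)\setminus V_{n+1}$ has area at least $\pi t_p^2/2$. Since $Z_p\subset V_n\setminus V_{n+1}$, these sets are pairwise disjoint over all $n$ and all $p\in P_n$.

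If $\g_{pq}\in\A$, then $t_p\leq\diam\g_{pq}\leq100C_1t_p$. If in addition $\g_{pq}\subset B(z,r)$, then $Z_p\subset B(z,3r)$. Each $p$ belongs to at most $N_0$ arcs. Hence the sum in (P) is at most $18N_0(100C_1)^2r^2$.
\end{proof}

\subsection{Short curves in the image}
Fix now a map $f$ as in Proposition \ref{prop:network}(iii), and put $Y=f(X)$. Implicit constants depend only on $C,K,L$. For distinct $x,y\in X$ we write
\[ B_{xy}=B(x,H|x-y|). \]
We first find short curves that leave $Y$ only where the network is available.

\begin{lem}\label{lem:A}
Let $x,y\in X$ be distinct, with $B_{xy}\subset U_n$. Then $f(x)$ and $f(y)$ are joined by a curve in $Y\cup f(V_n^*)$ of length $\lesssim|f(x)-f(y)|$.
\end{lem}

\begin{proof}
Define the \emph{depth} of the pair $(x,y)$ to be the number of squares $Q\in\W_n$ with $B_{xy}\subset B_Q$. We prove the lemma for pairs of depth at least $j$, by downward induction on $j=M,M-1,\dots,0$. The constant increases by a bounded factor at each of these steps. Let $r=|x-y|$.

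If the depth is at least $M$, then $B_{xy}\subset V_n$. Let $f(z)$ be a point of the segment $[f(x),f(y)]$. Then $|z-x|\leq\eta(1)r$, so
\[ d(z)\leq\eta(1)r\leq\theta(H-\eta(1))r\leq\theta\rho_n(z). \]
Hence the segment lies in $f(V_n^*)$, and it is the required curve.

Suppose now that the depth is at least $j$, where $j<M$. Take a chain \eqref{eq:chain} with $\kappa=1/(4A\eta(1))$, and let $\beta$ be the polygonal curve with vertices $f(x_0),\dots,f(x_J)$. By \eqref{eq:small}, $\ell(\beta)\lesssim|f(x)-f(y)|$. If $f(z)$ lies on $\beta$, then $|z-x_i|\leq\eta(1)\kappa r$ for some $i$. Therefore
\begin{equation}\label{eq:onbeta}
d(z)\leq r/(4A),\qquad|z-x|\leq(C+1)r.
\end{equation}

Consider a component $S$ of $[f(x_i),f(x_{i+1})]\setminus Y$. It is an open segment with endpoints in $Y$. Start at its midpoint and walk toward each endpoint, making each step half as long as the distance from its starting point to $Y$. Both walks converge to the endpoints of $S$. For each point $w$ visited, choose a nearest point $w^*\in Y$.

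For a step from $w$ to $w_1$, both $w^*$ and $w_1^*$ are within $2\dist(w,Y)$ of $w$, and
\begin{equation}\label{eq:step}
|w^*-w_1^*|\leq3\dist(w,Y)=6|w-w_1|.
\end{equation}
Write $w=f(z)$, $w^*=f(u)$, $w_1^*=f(v)$, and suppose that $u\neq v$. We claim that $B_{uv}\subset U_n$ and that $(u,v)$ has depth at least $j+1$.

Choose $Q\in\W$ containing $z$. The image of a point of $X$ nearest to $z$ is at distance at least $\dist(w,Y)$ from $w$. So the quasisymmetry of $f^{-1}$ and \eqref{eq:Whitney} give
\[ \max\{|u-z|,|v-z|\}\leq\eta(2)d(z)\leq5\eta(2)\diam Q. \]
By the choice of $A$, it follows that $B_{uv}\subset B_Q$. On the other hand, \eqref{eq:Whitney} and \eqref{eq:onbeta} give $4A\diam Q\leq r$, and hence
\[ B(c_Q,3A\diam Q)\subset B(z,r)\subset B_{xy}\subset U_n. \]
Thus $Q\in\W_n$ and $B_{uv}\subset B_Q\subsetneq B_{xy}$. Every square counted in the depth of $(x,y)$ is counted for $(u,v)$, and $Q$ is an additional one. This proves the claim.

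By the induction hypothesis and \eqref{eq:step}, the points $w^*$ and $w_1^*$ are joined in $Y\cup f(V_n^*)$ by a curve of length $\lesssim|w-w_1|$. This is trivially true also when $u=v$. The points $w^*$ converge to the endpoints of $S$. Concatenating, we obtain a curve in $Y\cup f(V_n^*)$ that joins these endpoints and has length $\lesssim\ell(S)$. Replacing every component $S$ in this way completes the induction.
\end{proof}

Next we move these curves onto the network. Let $\omega_n(z)=\diam f(B(z,\rho_n(z)))$ for $z\in V_n$, and let $\omega_n(z)=0$ otherwise.

\begin{lem}\label{lem:B}
Let $x,y\in X$ be distinct, with $B_{xy}\subset U_n$. Then $f(\pi_n(x))$ and $f(\pi_n(y))$ are joined by a curve in $Y$ of length
\[ \lesssim|f(x)-f(y)|+\omega_n(x)+\omega_n(y). \]
\end{lem}

\begin{proof}
Suppose first that $z,z'\in V_n^*$ and $|z-z'|\leq\theta\rho_n(z)$. Put $p=\pi_n(z)$ and $q=\pi_n(z')$. By \eqref{eq:pi},
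\[ |p-q|\leq6\theta\rho_n(z)\leq10\theta\rho_n(p). \]
So the arc $\g_{pq}$ exists. Since $p,q\in B(z,\rho_n(z))$, we have
\begin{equation}\label{eq:edge}
\ell(f(\g_{pq}))\leq L|f(p)-f(q)|\leq L\omega_n(z).
\end{equation}
Moreover, (Q1) gives $\omega_n(z)\simeq\omega_n(z')$, and also $\omega_n(z)\lesssim|f(z)-f(z')|$ in the case $|z-z'|=\theta\rho_n(z)$.

Let $\beta:[0,1]\to\C$ be the curve given by Lemma \ref{lem:A}, and let $\alpha=f^{-1}\circ\beta$. The points of $\alpha$ in $V_n$ belong to $V_n^*$, and the other points of $\alpha$ belong to $X$.

Consider a component $I$ of $\alpha^{-1}(V_n)$. Starting from a parameter in $I$, walk along $\alpha$ in each of the two directions. From the current point $z$, go to the first point $z'$ with $|z-z'|=\theta\rho_n(z)$. If $\alpha$ ends before there is such a point, make a final step to its endpoint, $x$ or $y$. If the walk is infinite, then $\rho_n$ tends to $0$ along it. In that case the parameters converge to an endpoint of $I$, whose image under $\alpha$ lies in $X\setminus V_n$. By \eqref{eq:pi}, the points $\pi_n(z)$ converge to the same point.

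Replace $\beta|_I$ by the concatenation of the curves $f(\g_{pq})$ that correspond to all these steps, and do the same for every component. By \eqref{eq:edge}, the steps that are not final contribute total length $\lesssim\ell(\beta)$. There are at most two final steps altogether, and they contribute $\lesssim\omega_n(x)+\omega_n(y)$. The resulting curve lies in $Y$ and joins $f(\pi_n(x))$ to $f(\pi_n(y))$.
\end{proof}

\subsection{Closing the gaps}
Call a pair $(x,y)$ of points of $X$ \emph{admissible} if $\rho_{U_0}(x)>2b|x-y|$. By the choice of $U_0$, every pair in $X\cap B(0,R)$ is admissible.

\begin{lem}\label{lem:C}
Let $(x,y)$ be admissible. Then $f(x)$ and $f(y)$ are joined by a curve of length $\lesssim|f(x)-f(y)|$ that lies in $Y$, except for finitely many segments $[f(u),f(v)]$. Each pair $(u,v)$ is admissible, and these segments have total length at most $|f(x)-f(y)|/2$.
\end{lem}

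\begin{proof}
We call the exceptional segments \emph{gaps}. Let $r=|x-y|>0$, and choose $\tau>0$ with $2N_0\vartheta(3\tau)\leq1/4$. Put $V_{-1}=U_0$, $\rho_{-1}=\rho_{U_0}$, and $\G_{-1}=\emptyset$. By \eqref{eq:shrink}, there is a least $m\geq0$ with $\rho_m(x)\leq br$. Then $\rho_{m-1}(x)>br$. By \eqref{eq:N0}, at most $N_0$ arcs of generation $m-1$ meet the disk $B(x,br/2)=B(x,(C+2)r)$.

Take a chain \eqref{eq:chain} with $\kappa=\tau/H$. Form a graph whose vertices are the points $x_0,\dots,x_J$ and the arcs just mentioned, with two kinds of edges.
\begin{enumerate}
\item Join $x_i$ to $x_{i+1}$ if $\dist(x_i,\G_{m-1})\geq\tau r$.
\item Join $x_i$ to an arc $\g$ if $\dist(x_i,\g)<2\tau r$.
\end{enumerate}
If the condition in (1) fails, then $x_i$ and $x_{i+1}$ are joined to a common arc. So the graph contains a simple path from $x$ to $y$. This path has at most $J$ edges of the first kind and at most $2N_0$ edges of the second kind. We turn it into a curve from $f(\pi_m(x))$ to $f(\pi_m(y))$.

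For an edge of the first kind, $B_{x_ix_{i+1}}\subset B(x_i,\tau r)\subset V_{m-1}\setminus\G_{m-1}=U_m$. We use the curve from Lemma \ref{lem:B}, which joins $f(\pi_m(x_i))$ to $f(\pi_m(x_{i+1}))$ in $Y$. Since $\rho_m\leq(b+C)r$ on $\overline B(x,Cr)$, its length is $\lesssim|f(x)-f(y)|$ by (Q1).

For an edge of the second kind, choose $u\in\g$ with $|x_i-u|<2\tau r$. Since $u\notin V_m$, we have $\rho_m(x_i)<2\tau r$. So \eqref{eq:pi} gives $|u-\pi_m(x_i)|\leq3\tau r$. We use the gap $[f(u),f(\pi_m(x_i))]$. By \eqref{eq:small}, its length is at most $\vartheta(3\tau)|f(x)-f(y)|$.

When the path passes through a vertex $\g$, it selects in this way two points $u,u'\in\g\cap B(x,br)$. We join their images along $f(\g)$, with length at most $L|f(u)-f(u')|\lesssim|f(x)-f(y)|$.

Finally, we add the gaps $[f(x),f(\pi_m(x))]$ and $[f(y),f(\pi_m(y))]$. By \eqref{eq:pi}, both $x$ and $y$ are moved by at most $2\theta(b+1)r$ under $\pi_m$. By \eqref{eq:small} and \eqref{eq:theta}, each of these two gaps has length at most $|f(x)-f(y)|/8$. The bounds on the total length and on the length of the gaps follow.

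Every gap has the form $[f(u),f(v)]$, where $u,v\in X$, $|u-x|\leq br$, and $|u-v|\leq r/2$. Hence $\rho_{U_0}(u)>br\geq2b|u-v|$, and $(u,v)$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:network}]
Only (iii) remains. Let $x,y\in X\cap B(0,R)$ and $\delta=|f(x)-f(y)|$. Let $\beta_1$ be the curve given by Lemma \ref{lem:C}. Obtain $\beta_{k+1}$ from $\beta_k$ by applying the lemma to each gap. The gaps of $\beta_k$ have total length at most $2^{-k}\delta$. Therefore $\ell(\beta_k)\lesssim\delta$ uniformly in $k$, and $\beta_k$ lies within $2^{-k}\delta$ of $Y$. By the Arzel\`a--Ascoli theorem, a subsequence converges, after reparametrization, to a curve from $f(x)$ to $f(y)$ of length $\lesssim\delta$. Since $Y$ is closed, this curve lies in $Y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}

Theorem \ref{thm:main} is the case $k=1$ of the following quantitative statement.

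\begin{thm}\label{thm:quant}
Let $X_1,\dots,X_k\subset\C$ be closed sets of $C$-bounded turning. There exists a $K$-quasiconformal map $f$ such that each $f(X_j)$ is $L$-quasiconvex, where $K$ depends only on $C$, and $L$ depends only on $C$ and $k$.

Conversely, if $f$ is $K$-quasiconformal and $f(X)$ is $L$-quasiconvex, then $X$ is of $C$-bounded turning, with $C$ depending only on $K$ and $L$.
\end{thm}

\begin{proof}
The converse follows from (Q1), because an $L$-quasiconvex set is of $L$-bounded turning.

Let $K_0=K_0(C)$ be the constant in Proposition \ref{prop:network}(i), and set $K=2K_0$. Fix $R>0$ and apply Proposition \ref{prop:network}, with this $K$, to each $X_j$. The union of the $k$ families satisfies (M) and (P), with constants depending only on $C$ and $k$. By Theorem \ref{thm:rect}, some $K$-quasiconformal map $f_R$ makes all its arcs uniformly chord-arc. After composing with a similarity, we may assume that $f_R$ fixes $0$ and $1$.

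By Proposition \ref{prop:network}(iii), for $x,y\in X_j\cap B(0,R)$ the points $f_R(x),f_R(y)$ are joined in $f_R(X_j)$ by a curve of length at most $L|f_R(x)-f_R(y)|$, where $L=L(C,k)$. By (Q3), along some sequence $R\to\infty$ the maps $f_R$ and their inverses converge locally uniformly to a $K$-quasiconformal map $f$ and its inverse. For fixed $x,y\in X_j$, a subsequence of the curves converges to a curve of length at most $L|f(x)-f(y)|$. It lies in $f(X_j)$, because $X_j$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disks}]
Write $D_i=\psi_i(B(0,1))$, and let $\A$ consist of the images under the maps $\psi_i$ of the upper and lower unit semicircles. These are uniform quasiarcs, and their diameters are comparable to those of the corresponding $D_i$. By (Q1) and (Q2), $\area D_i\simeq(\diam D_i)^2$. By the same facts, if $\partial D_i$ meets $B(z,r)$ and $\diam D_i\geq r$, then $\area(D_i\cap B(z,2r))\gtrsim r^2$. Since the domains are disjoint, these two estimates give (P) and (M), respectively.

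Let $f$ be given by Theorem \ref{thm:rect}. Any two points $x,y\in f(\partial D_i)$ bound a subarc of diameter $\lesssim|x-y|$, by (Q1). This subarc is a union of at most three subarcs of members of $f(\A)$, so its length is $\lesssim|x-y|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:John}]
By a theorem of N\"akki and V\"ais\"al\"a \cite[Theorem 4.5]{NV91}, $D$ is a John domain if and only if $\C\setminus D$ is of bounded turning. By a theorem of Koskela, Miranda and Shanmugalingam \cite{KMS10}, a bounded simply connected planar domain is a $BV$-extension domain if and only if its complement is quasiconvex. Apply Theorem \ref{thm:main} to $X=\C\setminus D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Julia}]
Let $X$ be the filled Julia set of the polynomial $P$. By a theorem of Carleson, Jones and Yoccoz \cite[Theorem 1.1]{CJY94}, $P$ is semihyperbolic if and only if its basin of infinity is a John domain in the Riemann sphere. This basin is simply connected, so by \cite[Theorem 4.5]{NV91} the condition holds if and only if $X$ is of bounded turning. For any quasiconformal map $f$, the conjugate $f\circ P\circ f^{-1}$ is uniformly quasiregular and has filled Julia set $f(X)$. The result follows from Theorem \ref{thm:main}.
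\end{proof}

\end{document}
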